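\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{im}

\begin{document}
\title[The Hodge Laplacian on abelian covers]{The Hodge Laplacian at low energy on abelian covers of K\"ahler manifolds: Riesz transform, Sobolev estimates and analytic torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
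Let $X$ be a closed Riemannian manifold with the homotopy type of a compact K\"ahler manifold. We prove that on the abelian covers of $X$, the operator $d+\delta$ has a Mikhlin functional calculus on $L^p$ for all $1<p<\infty$, with constants independent of the cover. No curvature condition is imposed, and the space of $L^2$ harmonic forms may be infinite dimensional. It follows that the Riesz transform on forms is bounded, and that the $L^p$ Hodge decomposition holds, in every degree and for all such $p$. We then find the exact range of the Sobolev inequalities for $d+\delta$, and prove convergence of the normalized analytic torsion along all abelian towers.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X,g)$ be a closed connected Riemannian manifold of dimension $n$. An \emph{abelian cover} of $X$ is a connected Galois cover $M\to X$ whose deck group $\Gamma$ is abelian, finite or infinite. We give $M$ the lifted metric. On forms on $M$ we consider $D=d+\delta$, the Hodge Laplacian $\Delta=D^2$, its restriction $\Delta_q$ to $q$-forms, and the orthogonal projector $\Pi$ onto $\ker_{L^2}\Delta$. Our only assumption is topological:
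\begin{equation}\label{K}
X\text{ is homotopy equivalent to a compact K\"ahler manifold.}
\end{equation}
The metric $g$ is arbitrary. A basic example of $M$ is a smooth complex submanifold of $\C^N$ invariant under a lattice of full rank, such as the zero set of a generic theta function.

For a function $F:\R\to\C$ which is smooth away from $0$, set
\[
\|F\|_{(k)}=|F(0)|+\max_{0\le j\le k}\ \sup_{\lambda\ne0}|\lambda^jF^{(j)}(\lambda)|.
\]

\begin{theorem}\label{main}
Assume \eqref{K}. There is an integer $k$, and for each $p\in(1,\infty)$ a constant $C_p$, both depending on $(X,g)$, such that on every abelian cover $M$ of $X$,
\[
\|F(D)u\|_{L^p(M)}\le C_p\,\|F\|_{(k)}\,\|u\|_{L^p(M)}
\]
for all such $F$ and all forms $u\in L^2\cap L^p$.
\end{theorem}

In particular $e^{-t\Delta}$ and $\lambda^2(\Delta+\lambda^2)^{-1}$ remain bounded on $L^p$ as $t\to\infty$ and $\lambda\to0$.

The difficulty is at low energy. Bloch theory turns $F(D)$ into a Fourier multiplier on the group $\T$ of unitary characters of $\Gamma$. This multiplier can be singular wherever the twisted Betti numbers $h^q(\chi)=\dim H^q(X,L_\chi)$ jump. For functions this happens only at the trivial character. For forms the jump loci can have positive dimension and many intersecting components. For instance, blow up an abelian variety along disjoint translates of abelian subvarieties $B_1,\dots,B_l$ of codimension at least two. The cohomology then jumps along each of the subtori $\{\chi:\chi|_{\pi_1(B_i)}=1\}$. Near their intersections $D$ has small eigenvalues of several different sizes.

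We start from the theorem of Green and Lazarsfeld \cite{GL} that on a K\"ahler manifold the twisted cohomology is locally computed by a complex depending linearly on the character. Applying it repeatedly, we show in Proposition \ref{conj} that on anisotropic boxes adapted to all the jump loci at once, the low energy complex is \emph{constant} up to a bounded conjugation. Only its inner product varies. The functional calculus is uniformly smooth in the inner product, however small the eigenvalues are, and multiparameter Littlewood--Paley theory then applies.

\begin{remark}
Condition \eqref{K} passes to finite covers, so the boundedness in Theorem \ref{main} holds on each cover with virtually abelian deck group. We do not know whether it holds for nilpotent deck groups. Without \eqref{K}, the jump loci can be essentially arbitrary algebraic sets defined over $\Z$ \cite{W2}. In view of Fefferman's theorem on the ball multiplier \cite{Fe}, one should not expect a result of this kind for general $X$.
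\end{remark}

\textbf{Application to the Riesz transform on forms.}
The Riesz transform on $q$-forms is $T_q=D\Delta_q^{-1/2}$, taken to be zero on harmonic forms. It is the restriction of $\sgn(D)$ to $q$-forms. The question of its $L^p$ boundedness, and the related question of the $L^p$ Hodge decomposition, go back to Strichartz \cite{St}.

Much is known for $q=0$. The periodic case was treated by Avellaneda--Lin \cite{AL}, groups of polynomial growth by Alexopoulos \cite{Al}, and covers of polynomial growth by Dungey \cite{Du}. For $1<p\le2$ on arbitrary complete manifolds, see the recent work of Chen--Jiang--Li--Li \cite{CJLL} on the Coulhon--Duong conjecture.

For forms, Bakry \cite{Ba} proved boundedness when the Weitzenb\"ock curvature is nonnegative, and Coulhon--Devyver--Sikora \cite{CDS} obtained heat kernel bounds when its negative part is small at infinity. Auscher--McIntosh--Russ \cite{AMR} proved boundedness on Hardy spaces adapted to $D$, and M\"uller--Peloso--Ricci \cite{MPR} treated the Heisenberg group. Under bounded curvature there are results for local transforms, in which the low energies are removed; see Han--Wang \cite{HW}. On asymptotically conic manifolds without zero resonances, Guillarmou and Sher \cite{GS} found the exact range of $p$. It depends on the topology and on the decay of the $L^2$ harmonic forms, and is often smaller than $(1,\infty)$.

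We ask the questions of \cite{GS} for manifolds whose curvature has no sign and does not decay, and whose topology may be infinite. The answer is the full range.

\begin{theorem}\label{riesz}
Assume \eqref{K} and let $1<p<\infty$. For every $q$, the operators $T_q$ and $\Pi$ are bounded on $L^p(M)$, uniformly over all abelian covers $M$ of $X$. There is a topological direct sum decomposition
\[
L^p(M;\Lambda^q)=\ker_{L^p}\Delta_q\ \oplus\ \overline{dC_0^\infty(M;\Lambda^{q-1})}\ \oplus\ \overline{\delta C_0^\infty(M;\Lambda^{q+1})},
\]
and the sum of the first two terms is the space of closed $L^p$ forms.
\end{theorem}

Recall that reduced $L^p$ cohomology is the quotient of the closed $L^p$ forms by $\overline{dC_0^\infty}$.

\begin{corollary}\label{kahler}
Let $M$ be an abelian cover of a compact K\"ahler manifold of complex dimension $m$, and let $1<p<\infty$. The reduced $L^p$ cohomology of $M$ decomposes by bidegree and satisfies the hard Lefschetz theorem. The Bergman projection onto $L^2$ holomorphic $m$-forms is bounded on $L^p$.
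\end{corollary}

\textbf{Application to Sobolev estimates.}
The jump loci do not restrict the range of the Riesz transform, but they determine the Sobolev exponents. Let $\Sigma_q\subset\T$ be the set of characters near which $h^q$ is not constant. Let $\nu_q$ be its real codimension, with $\nu_q=\infty$ if it is empty. We write $\Tr_\Gamma$ for the integral of the pointwise trace of a kernel over a fundamental domain.

\begin{theorem}\label{sob}
Assume \eqref{K} and fix an abelian cover $M$. If $\nu_q<\infty$, then
\begin{equation}\label{NS}
C^{-1}t^{-\nu_q/2}\le\Tr_\Gamma\big(e^{-t\Delta_q}(1-\Pi)\big)\le Ct^{-\nu_q/2},\qquad t\ge1,
\end{equation}
and if $\nu_q=\infty$ this trace decays exponentially. For $1<p\le r<\infty$, the inequality
\begin{equation}\label{sobineq}
\|(1-\Pi)v\|_{L^r}\le C\|Dv\|_{L^p},\qquad v\in C_0^\infty(M;\Lambda^q),
\end{equation}
holds if and only if $1/\nu_q\le 1/p-1/r\le1/n$. If $2/\nu_q\le1/p-1/r\le2/n$, then $\|(1-\Pi)v\|_{L^r}\le C\|\Delta_qv\|_{L^p}$.
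\end{theorem}

For a general $X$, Lott \cite{Lo} showed that the decay exponent on a $\Z^b$-cover, the Novikov--Shubin invariant, is positive and rational when it is finite. Estimate \eqref{NS} identifies it under \eqref{K} and shows that no logarithm occurs.\\

\textbf{Abelian towers and analytic torsion.}
For a closed manifold, let $\det\Delta_q$ be the zeta-regularized product of the positive eigenvalues. The logarithm of the analytic torsion is $\frac12\sum_q(-1)^{q+1}q\log\det\Delta_q$. As in the degenerations studied in \cite{GS}, the obstacle to finding its asymptotics is the presence of small eigenvalues. Here they can be controlled.

\begin{theorem}\label{tors}
Assume \eqref{K}. There is $C$ such that on any abelian cover of finite degree $N$, and for any $\lambda\le1$, the operator $\Delta$ has at most $CN\sqrt\lambda$ eigenvalues in $(0,\lambda]$.

Let $M$ be an abelian cover, and let $\Gamma_j\subset\Gamma$ be subgroups of finite index such that each nontrivial element of $\Gamma$ lies in only finitely many of them. Then for each $q$,
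\[
\lim_{j\to\infty}\frac{\log\det\Delta_q^{M/\Gamma_j}}{[\Gamma:\Gamma_j]}=\int_\T\log\det\Delta_{q,\chi}\,d\chi,
\]
where $\Delta_{q,\chi}$ is the Laplacian on $X$ twisted by $\chi$. In particular the normalized logarithm of the analytic torsion converges to the $L^2$ analytic torsion of $M$.
\end{theorem}

The last assertion is the abelian case of the approximation conjecture for torsion \cite{Lu}, for manifolds satisfying \eqref{K}. For general $X$ and $\Gamma$ of rank at least two, that conjecture leads to Diophantine problems; see \cite{Le,DH} for partial results.\\

\textbf{Outline.}
Section \ref{s2} describes the twisted de Rham complex at low energy. Section \ref{s3} sets up the multiplier calculus, and Theorem \ref{main} is proved in Section \ref{s4}. The three applications occupy Sections \ref{s5}, \ref{s6} and \ref{s7}.

\section{Twisted Laplacians, linear models and jump loci}\label{s2}

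In this section we fix an abelian cover $M$ and a smooth homotopy equivalence $f:X\to Y$ to a compact K\"ahler manifold. Constants may depend on both.

\subsection{Bloch decomposition}
Let $\T=\operatorname{Hom}(\Gamma,U(1))$, with its Haar probability measure. Its Lie algebra is
\[
V=\operatorname{Hom}(\Gamma,\R)\subset H^1(X,\R)=H^1(Y,\R).
\]
Put $b=\dim V$ and $V_\C=V\otimes\C$, and fix a Euclidean norm on $V$. Distances on $\T$ are truncated at $1$, and the distance to the empty set is $1$. We represent $\eta\in V_\C$ by a harmonic $1$-form on $Y$, and by the pullback of this form on $X$.

For $\chi\in\T$, forms on $X$ with values in the flat Hermitian line bundle $L_\chi$ are the forms $u$ on $M$ with $\gamma^*u=\chi(\gamma)u$. Let $D_\chi$ and $\Delta_\chi$ be the corresponding operators on $X$. The Bloch transform $\hat u(\chi)=\sum_\gamma\overline{\chi(\gamma)}\gamma^*u$ is unitary, and identifies $F(D)$ with the direct integral of the $F(D_\chi)$.

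For $\eta\in V$, let $\phi_\eta$ be the primitive of $\eta$ on $M$ vanishing at a base point. Multiplication by $e^{i\phi_\eta}$ identifies $L_\chi$-valued forms unitarily with $L_{\chi e^{i\eta}}$-valued forms. Under this identification $d$, $\delta$ and $D_{\chi e^{i\eta}}$ become
\[
d_\eta=d+i\eta\wedge,\qquad\delta_\eta=\delta-i\,\iota_\eta,\qquad D_\chi(\eta)=d_\eta+\delta_\eta,
\]
where $\iota_\eta$ is contraction. These expressions are affine in $\eta$, and we use them for $\eta\in V_\C$ as well.

For small $\eta\in V_\C$, let $Q_\chi(\eta)$ be the Riesz projector of $D_\chi(\eta)^2$ associated with a small fixed circle about $0$, and let $E_\chi(\eta)$ be its range. The $Q_\chi(\eta)$ form a holomorphic family of finite rank smoothing operators. They preserve degrees and commute with $d_\eta$ and $\delta_\eta$.

\subsection{The linear model}
Let $H_\chi=H^*(Y,L_\chi)$, a finite dimensional graded Hermitian space. For $\eta\in V_\C$, let $a_\chi(\eta)$ be the cup product with $i\eta$ on $H_\chi$. It is linear in $\eta$ and has square zero.

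The next result is the de Rham form of the linearity theorem of \cite{GL}; see also \cite{PS,BW}. We include a proof, by the $dd^c$ argument of \cite{DGMS}, because we need it for the spectral subspaces of an arbitrary metric.

\begin{proposition}\label{linear}
For small $\eta\in V_\C$ there are graded isomorphisms $J_\chi(\eta):H_\chi\to E_\chi(\eta)$, holomorphic in $\eta$, such that $d_\eta J_\chi(\eta)=J_\chi(\eta)a_\chi(\eta)$.
\end{proposition}

\begin{proof}
We first work with $L_\chi$-valued forms on $Y$ and the K\"ahler metric. Identify $H_\chi$ with the harmonic forms. Let $\Pi_0$ be the harmonic projector, and let $K$ be the codifferential composed with the Green operator, so that $dK+Kd=1-\Pi_0$. The K\"ahler identities hold for flat unitary coefficients. They give
\[
\ker d^c=H_\chi\oplus\im d^c,\qquad Kd^c=-d^cK,
\]
so $K$ maps $\ker d^c$ into $\im d^c$. The operator $t=i\eta\wedge$ preserves both $\ker d^c$ and $\im d^c$, since $d^c\eta=0$.

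For small $\eta$ and $u\in H_\chi$, put
\[
w=I(\eta)u=\sum_{j\ge0}(-Kt)^ju.
\]
The series converges in $L^2$, and $w$ is smooth because $w+Ktw=u$. The terms with $j\ge1$ lie in $\im d^c$. Hence $\Pi_0tw=\Pi_0tu=a_\chi(\eta)u$. Using $td_\eta=-dt$, we find
\[
(1+Kt)d_\eta w=dw+tw-Kdtw=d(w+Ktw)+\Pi_0tw=a_\chi(\eta)u.
\]
This says that $d_\eta I(\eta)=I(\eta)a_\chi(\eta)$.

Now set $J_\chi(\eta)=Q_\chi(\eta)f^*I(\eta)$. It is a holomorphic family of chain maps. At $\eta=0$ it is the isomorphism induced by $f$ on cohomology, so it is an isomorphism for small $\eta$.
\end{proof}

For real $\eta$, the Gram matrix $G(\eta)=J_\chi(\eta)^*J_\chi(\eta)$ is smooth and positive definite. Through $J_\chi(\eta)$, the restriction of $D_\chi(\eta)$ to $E_\chi(\eta)$ becomes
\begin{equation}\label{Adef}
A(\eta)=a_\chi(\eta)+G(\eta)^{-1}a_\chi(\eta)^*G(\eta).
\end{equation}
Also, for small real $\eta$,
\begin{equation}\label{betti}
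h^q(\chi e^{i\eta})=\dim H^q(H_\chi,a_\chi(\eta)).
\end{equation}

\subsection{Jump loci}
A \emph{torsion coset} in $\T$ is a translate of a closed connected subgroup by an element of finite order. We use the following structure theorem. It is due to Wang \cite{W1} in this generality, after Green--Lazarsfeld \cite{GL}, Arapura \cite{Ar} and Simpson \cite{Si}.

\begin{theorem}\label{structure}
Let $Y$ be a compact K\"ahler manifold. For all $q$ and $m$, the set of $\chi\in\operatorname{Hom}(\pi_1(Y),\C^*)$ with $\dim H^q(Y,L_\chi)\ge m$ is a finite union of translates of algebraic subtori by torsion characters.
\end{theorem}

Consequently, for $\mathbf m=(m_0,\dots,m_n)$, the set
\[
\Sigma(\mathbf m)=\{\chi\in\T:\ h^q(\chi)\ge m_q\text{ for all }q\}
\]
is a finite union of torsion cosets. We call the maximal ones its components. Let $\W$ be the collection of all components of positive codimension of all the $\Sigma(\mathbf m)$. It is finite, as the $h^q$ are bounded. Each $\Sigma_q$ is a union of members of $\W$. Let $\A_\chi$ be the family of tangent spaces to the members of $\W$ passing through $\chi$.

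\begin{lemma}\label{kernel}
Let $N_\chi=\{\eta\in V:a_\chi(\eta)=0\}$. Every $W\in\A_\chi$ contains $N_\chi$. If $N_\chi\ne V$, then $N_\chi\in\A_\chi$.
\end{lemma}

\begin{proof}
Consider the set of $\eta\in V$ such that $\dim H^q(H_\chi,a_\chi(\eta))\ge m_q$ for all $q$. It is invariant under dilations. By \eqref{betti} it is therefore the union of the tangent spaces to the components of $\Sigma(\mathbf m)$ through $\chi$. It is also invariant under translation by $N_\chi$, so each of these maximal subspaces contains $N_\chi$. For $m_q=h^q(\chi)$ the set is exactly $N_\chi$.
\end{proof}

In the same way, the set $R_{q,\chi}$ of $\eta\in V$ at which $\dim H^q(H_\chi,a_\chi(\eta))$ exceeds its minimum is a union of members of $\A_\chi$. It is the tangent cone of $\Sigma_q$ at $\chi$, and is empty if $\chi\notin\Sigma_q$.

\subsection{Conjugation near the jump loci}
For a subspace $W\subset V$, let $\pi_W$ be the orthogonal projection onto $W^\perp$, extended to $V_\C$. If $\eta\in V$ lies in no member of $\A_\chi$, define the box
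\[
\Omega_\epsilon(\eta)=\{\zeta\in V_\C:\ |\pi_W(\zeta-\eta)|<\epsilon|\pi_W\eta|\ \text{ for all }W\in\A_\chi\}.
\]
We write $a_\chi^q$ for the restriction of $a_\chi$ to degree $q$.

\begin{proposition}\label{conj}
For each $\chi\in\T$ there are $\epsilon,c,C>0$ with the following properties.

a) If $\eta\in V$ lies in no member of $\A_\chi$, there is a holomorphic family $\Theta(\zeta)$, $\zeta\in\Omega_\epsilon(\eta)$, of graded automorphisms of $H_\chi$ such that
\[
a_\chi(\zeta)=\Theta(\zeta)a_\chi(\eta)\Theta(\zeta)^{-1},\qquad\|\Theta(\zeta)\|+\|\Theta(\zeta)^{-1}\|\le C.
\]

b) For such $\eta$, the nonzero singular values of $a_\chi^{q-1}(\eta)$ and $a_\chi^q(\eta)$ are at least $c\dist(\eta,R_{q,\chi})$.

c) For every $\eta\in V$, the nonzero singular values of $a_\chi(\eta)$ are at least
\[
c\min\{|\pi_W\eta|:\ W\in\A_\chi,\ \eta\notin W\}.
\]
\end{proposition}

\begin{proof}
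We argue by induction on $\dim H_\chi$. If $a_\chi$ vanishes identically, take $\Theta=1$. Otherwise $N=N_\chi$ belongs to $\A_\chi$.

Choose $\tau>0$ so small that Proposition \ref{linear} holds for $|\eta|\le2\tau$, and that in the chart $\eta\mapsto\chi e^{i\eta}$, $|\eta|\le2\tau$, the members of $\W$ appear exactly as the subspaces in $\A_\chi$. Let $S$ be the sphere of radius $\tau$ in $N^\perp$.

\emph{Splitting near a point of $S$.} Take $\eta_0\in S$ and put $\chi'=\chi e^{i\eta_0}$. Since $a_\chi(\eta_0)\ne0$, formula \eqref{betti} gives $\dim H_{\chi'}<\dim H_\chi$, so the induction hypothesis applies to $\chi'$. By the choice of $\tau$,
\begin{equation}\label{incl}
\A_{\chi'}\subset\A_\chi,\qquad R_{q,\chi'}\subset R_{q,\chi}.
\end{equation}
The Betti numbers of $a_\chi(s\eta_0)$ do not depend on $s\neq0$. Applying \eqref{betti} at $\chi$ and at $\chi'$, we see that $a_{\chi'}(s\eta_0)$ has cohomology of dimension $\dim H_{\chi'}$ for small $s$. Hence
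\begin{equation}\label{radial}
a_{\chi'}(\eta_0)=0.
\end{equation}

For $\zeta\in V_\C$ near $\eta_0$, split $E_\chi(\zeta)$ according to whether the eigenvalues of $D_\chi(\zeta)^2$ tend to zero as $\zeta\to\eta_0$. This gives two holomorphic subcomplexes. The first is $E_{\chi'}(\zeta-\eta_0)$. The second is acyclic, because the Laplacian is invertible on it. In the second, choose holomorphic homogeneous sections $v_l(\zeta)$ which at $\eta_0$ form a basis of a complement to the kernel of the differential. Then the $v_l(\zeta)$ and $d_\zeta v_l(\zeta)$ form a frame in which the differential is a constant matrix $a_0$.

Proposition \ref{linear} at $\chi$ and at $\chi'$, together with \eqref{radial}, now gives holomorphic graded isomorphisms $\Phi(\zeta)$ near $\eta_0$ with
\begin{equation}\label{split}
a_\chi(\zeta)=\Phi(\zeta)\big(a_{\chi'}(\zeta)\oplus a_0\big)\Phi(\zeta)^{-1}.
\end{equation}
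As $S$ is compact, there are finitely many points $\eta_0$ and an $\epsilon>0$ such that every complex ball of radius $\epsilon\tau$ centred on $S$ lies in the domain of one of the $\Phi$, with $\Phi^{\pm1}$ uniformly bounded there. We take $\epsilon$ no larger than its values at the finitely many $\chi'$.

\emph{Reduction to $S$.} If $\eta\in N$ there is nothing to prove. Otherwise apply the linear map $\zeta\mapsto\tau\pi_N\zeta/|\pi_N\eta|$. By Lemma \ref{kernel} it multiplies $a_\chi(\zeta)$ and all the $\pi_W\zeta$ by the same positive number. The three statements are invariant under this operation. We may thus assume that $\eta\in S$, and in a) that $|\zeta-\eta|<\epsilon\tau$. The latter inequality is the condition $W=N$ in the definition of the box.

\emph{Conclusion.} Let $\Theta'$ be the family given by a) for $\chi'$ at the point $\eta$. By \eqref{incl} it is defined on $\Omega_\epsilon(\eta)$. Then
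\[
\Theta(\zeta)=\Phi(\zeta)\big(\Theta'(\zeta)\oplus1\big)\Phi(\eta)^{-1}
\]
proves a). By \eqref{split}, in each degree the singular values of $a_\chi(\eta)$ are comparable to those of $a_{\chi'}(\eta)\oplus a_0$. Those of $a_{\chi'}(\eta)$ satisfy b) and c) by induction and \eqref{incl}. The nonzero ones of $a_0$ are bounded below by a constant. This suffices for c), since $|\pi_N\eta|=\tau$. It suffices for b) as well: either $a^{q-1}_\chi$ and $a^q_\chi$ vanish identically, or $0\in R_{q,\chi}$ and $\dist(\eta,R_{q,\chi})\le\tau$.
\end{proof}

Let $\lambda_q(\chi)$ be the least positive eigenvalue of $\Delta_{q,\chi}$. Let $\vartheta(\chi)\in(0,1]$ be the distance from $\chi$ to the union of those members of $\W$ which do not contain $\chi$.

\begin{corollary}\label{eig}
For all $\chi\in\T$ we have $\lambda_q(\chi)\ge c\,\vartheta(\chi)^2$. If $\chi$ lies in no member of $\W$, then
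\[
c\dist(\chi,\Sigma_q)^2\le\lambda_q(\chi)\le C\dist(\chi,\Sigma_q)^2.
\]
\end{corollary}

\begin{proof}
Cover $\T$ by finitely many small charts as above. In each chart the eigenvalues on the complement of $E_\chi(\eta)$ are bounded below. On $E_\chi(\eta)$, the positive eigenvalues in degree $q$ are comparable to the squares of the nonzero singular values of $a_\chi^{q-1}(\eta)$ and $a^q_\chi(\eta)$. Both lower bounds thus follow from Proposition \ref{conj}.

For the upper bound, $\lambda_q$ is bounded, so we may suppose $\chi=\chi_0e^{i\eta}$ with $\chi_0\in\Sigma_q$ and $|\eta|=\dist(\chi,\Sigma_q)$. On $\ker\Delta_{q,\chi_0}$ we have $\|D_{\chi_0}(\eta)u\|\le C|\eta|\|u\|$. This space has dimension $h^q(\chi_0)>h^q(\chi)$, and the min-max principle concludes.
\end{proof}

\section{Multiplier calculus for low energy}\label{s3}

\subsection{Symbols adapted to a family of subspaces}
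Let $V\neq0$, and let $\A$ be a finite family of proper subspaces of $V$ which includes $\{0\}$. For $\eta$ outside their union, define a norm on $V$ by
\[
|v|_\eta^2=\sum_{W\in\A}\frac{|\pi_Wv|^2}{|\pi_W\eta|^2}.
\]
We write $\Op(m)$ for the Fourier multiplier with symbol $m$. The following is a variant of the Marcinkiewicz theorem. Its proof is the usual combination of square functions and iterated maximal functions. For nested subspaces these symbols are related to the flag multipliers of \cite{NRS}.

\begin{proposition}\label{mult}
Let $k_0>(b+1)|\A|+b$. Suppose that $m$ is smooth outside the union of $\A$ and satisfies
\begin{equation}\label{symbol}
|\partial_{v_1}\cdots\partial_{v_l}m(\eta)|\le B\,|v_1|_\eta\cdots|v_l|_\eta,\qquad0\le l\le k_0,
\end{equation}
for all constant vectors $v_1,\dots,v_l$. Then $\|\Op(m)\|_{L^p\to L^p}\le C(p,\A)B$ for $1<p<\infty$.
\end{proposition}

\begin{proof}
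Take $B=1$. Choose a real $\beta\in C_0^\infty((1/2,2))$ with $\sum_{j\in\Z}\beta(2^{-j}t)^4=1$ for $t>0$. For $j=(j_W)\in\Z^\A$, set
\[
\beta_j(\eta)=\prod_{W\in\A}\beta(2^{-j_W}|\pi_W\eta|),\qquad\|v\|_j^2=\sum_{W\in\A}4^{-j_W}|\pi_Wv|^2.
\]
Then $\sum_j\beta_j^4=1$ almost everywhere. For each $W$ and any choice of signs, Mikhlin's theorem on $W^\perp$ shows that $\sum_l\pm\beta(2^{-l}|\pi_W\eta|)$ is an $L^p$ multiplier, uniformly in the signs. Multiplying these and applying Khintchine's inequality in each index gives
\begin{equation}\label{LP}
\Big\|\Big(\sum_j|\Op(\beta_j)u|^2\Big)^{1/2}\Big\|_{L^p}\le C\|u\|_{L^p}.
\end{equation}

On the support of $\beta_j$, the norms $|\cdot|_\eta$ and $\|\cdot\|_j$ agree within a factor of $2$. So on the Euclidean space $(V,\|\cdot\|_j)$, the function $m\beta_j$ is supported in a ball of fixed radius and has uniformly bounded derivatives up to order $k_0$. Fourier inversion in orthonormal coordinates for this space gives
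\[
(m\beta_j)(\eta)=\int_{\R^b}c_j(y)e^{i\ell_{j,y}(\eta)}\,dy,\qquad|c_j(y)|\le C(1+|y|)^{-k_0},
\]
where $\ell_{j,y}$ is a linear form of norm $|y|$ on $(V,\|\cdot\|_j)$. Any such form can be written
\[
\ell_{j,y}(\eta)=\sum_W\langle y_W,2^{-j_W}\pi_W\eta\rangle,\qquad y_W\in W^\perp,\quad|y_W|\le|y|.
\]

The multiplier $e^{i\langle y_W,2^{-j_W}\pi_W\eta\rangle}\beta(2^{-j_W}|\pi_W\eta|)$ acts by convolution along $W^\perp$ with a fixed Schwartz function, translated by $y_W$ and then dilated. It is therefore dominated pointwise by $C(1+|y|)^{b+1}\mathcal M_W$, where $\mathcal M_W$ is the Hardy--Littlewood maximal operator along $W^\perp$. Let $\mathcal M$ be the composition of the $\mathcal M_W$ in some order. By the choice of $k_0$,
\[
|\Op(m\beta_j^2)u|\le C\mathcal Mu
\]
uniformly in $j$. Thus
\[
|\langle\Op(m)u,w\rangle|\le C\int\sum_j\mathcal M(\Op(\beta_j)u)\,|\Op(\beta_j)w|.
\]
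Each $\mathcal M_W$ is bounded on $L^p(\ell^2)$ by the Fefferman--Stein inequality \cite{Gr}. The Cauchy--Schwarz and H\"older inequalities, and \eqref{LP} for $p$ and $p'$, finish the proof.
\end{proof}

\subsection{Varying the inner product of a complex}
The operators in the next lemma are finite dimensional cases of the perturbed Dirac operators of Axelsson--Keith--McIntosh \cite{AKM}. What matters is that the bound does not depend on the differential.

\begin{lemma}\label{matrix}
Let $H$ be a finite dimensional Hermitian space and $a$ an endomorphism with $a^2=0$. Let $G(x)$ be a smooth family of positive Hermitian endomorphisms, defined near $x_0\in\R^b$, and put $A(x)=a+G(x)^{-1}a^*G(x)$. Suppose that $G^{-1}$, $G$ and the derivatives of $G$ up to order $l$ are bounded by $C_0$ at $x_0$. Then for $F(0)=0$ and $|\alpha|\le l$,
\[
\|\partial_x^\alpha F(A(x))|_{x=x_0}\|\le C\|F\|_{(k)},
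\]
where $k$ depends only on $l$, and $C$ only on $l$, $b$, $C_0$ and $\dim H$.
\end{lemma}

\begin{proof}
Using the inner product defined by $G(x_0)$, we may assume $G(x_0)=1$. Decompose $F$ smoothly into pieces supported in $2^{j-1}\le|\lambda|\le2^{j+1}$. The kernel of $A(x)$ has the dimension of the cohomology of $a$, which does not depend on $x$. Hence near $x_0$ at most $3\dim H$ pieces contribute to $F(A(x))$. Replacing $a$ by $2^{-j}a$ does not change the hypotheses. So we may assume that $F$ is supported in $1/2\le|\lambda|\le2$.

Let $z\notin\R$ with $|z|\le4$. Define $U:H\to H\oplus H$ by $Uu=(u,au)$. Then
\[
G(z-A)=zG-Ga-a^*G=U^*LU,\qquad L=\begin{pmatrix}zG&-G\\-G&0\end{pmatrix}.
\]
Put $\mathcal R(x)=U(U^*L(x)U)^{-1}U^*$. Its upper left entry is $(z-A)^{-1}G^{-1}$, and
\begin{equation}\label{deriv}
\partial\mathcal R=-\mathcal R(\partial L)\mathcal R.
\end{equation}
At $x_0$, with $A=a+a^*$ and $R=(z-A)^{-1}$,
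\[
\mathcal R=\begin{pmatrix}R&Ra^*\\aR&aRa^*\end{pmatrix}.
\]
Since $\|au\|\le\|Au\|$, the first three entries are $O(|\operatorname{Im}z|^{-1})$. For the last, $A^2$ commutes with $a$ and $a^*$, and $aAa^*=0$. Therefore
\[
aRa^*=a(z+A)a^*(z^2-A^2)^{-1}=z\,aa^*(z^2-A^2)^{-1}.
\]
As $0\le aa^*\le A^2$, this is $O(|\operatorname{Im}z|^{-2})$, independently of $a$.

By \eqref{deriv}, the derivatives of $(z-A(x))^{-1}$ of order at most $l$ at $x_0$ are thus $O(|\operatorname{Im}z|^{-2l-2})$. The lemma follows from the Helffer--Sj\"ostrand formula, with an almost analytic extension $\tilde F$ supported in $|z|\le4$ and satisfying $|\bar\partial\tilde F|\le C\|F\|_{(2l+3)}|\operatorname{Im}z|^{2l+2}$.
\end{proof}

\section{Functional calculus and the proof of Theorem \ref{main}}\label{s4}

We apply Section \ref{s2} to the maximal abelian cover $M_{\rm ab}$, with $\Gamma=H_1(X,\Z)$. If $b=0$ there are finitely many abelian covers, all compact, and the high energy argument below proves the theorem. So let $b>0$.

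Cover $\T$ by finitely many charts $\eta\mapsto\chi e^{i\eta}$, $|\eta|<\tau_\chi\le1$, on whose closures Proposition \ref{linear} holds. Choose $\lambda_0>0$ such that in each chart $|D_\chi(\eta)|>\lambda_0$ on the orthogonal complement of $E_\chi(\eta)$. Take $\varphi\in C_0^\infty((-\lambda_0,\lambda_0))$ equal to $1$ near $0$.

Subtracting a constant, we may assume $F(0)=0$. We normalize $\|F\|_{(k)}\le1$, with $k$ large, and treat $(1-\varphi)F$ and $\varphi F$ separately.

\subsection{High energy}
This is the standard finite propagation argument \cite{CGT}. The function $(1-\varphi)F$ is a symbol of order $0$. Split it as $F_1+F_2$ by cutting off its Fourier transform smoothly, so that $\hat F_1$ is supported in $|t|<\operatorname{inj}(X)/2$ and $\hat F_2$ vanishes near $0$.

On $X$, the operator $F_1(D)$ is pseudodifferential of order $0$ \cite[Ch.~XII]{Ta}, with kernel supported within distance $\operatorname{inj}(X)/2$ of the diagonal. On any cover, $F_1(D)$ is the lift of this operator. It is therefore bounded on $L^p$ uniformly in the cover.

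The function $\hat F_2$ and its derivatives decay to any prescribed order if $k$ is large. Finite propagation speed and local elliptic estimates then bound the kernel of $F_2(D)$ by $C(1+d(x,y))^{-b-1}$, on every cover. Balls of radius $R$ in an abelian cover have volume at most $C(1+R)^b$, so Schur's test applies uniformly.

\subsection{Low energy on the maximal abelian cover}
Assume for now that $F\in C_0^\infty((-\lambda_0,\lambda_0)\setminus\{0\})$. Then $F(D_\chi)$ is a smooth family of smoothing operators. Our bounds will depend only on $\|F\|_{(k)}$.

Fix one of the charts, centred at $\chi$, and put $\A=\A_\chi\cup\{\{0\}\}$. We claim that $F(A(\eta))$, with $A$ as in \eqref{Adef}, satisfies \eqref{symbol} in this chart.

Fix $\eta$ outside the union of $\A$, and let $\Theta$ be given by Proposition \ref{conj}. It is holomorphic and bounded, with its inverse, on the complex ball $|\zeta-\eta|_\eta<\epsilon$. By Cauchy's estimates, the derivatives of $\Theta^{\pm1}$ at $\eta$ are bounded in coordinates that are orthonormal for $|\cdot|_\eta$, uniformly in $\eta$. The same holds for $G$, since $|v|\le|v|_\eta$. For real $\zeta$ near $\eta$,
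\[
\Theta(\zeta)^{-1}A(\zeta)\Theta(\zeta)=a_\chi(\eta)+\tilde G(\zeta)^{-1}a_\chi(\eta)^*\tilde G(\zeta),\qquad\tilde G=\Theta^*G\,\Theta.
\]
On the right, the differential does not depend on $\zeta$. Lemma \ref{matrix} and the Leibniz rule prove the claim.

Let $e_1,\dots,e_N$ be an orthonormal basis of $H_\chi$. Let $\omega_j(\eta)$ be the restriction of $e^{i\phi_\eta}J_\chi(\eta)e_j$ to a relatively compact fundamental domain $\mathcal F$. By the choice of $\lambda_0$,
\begin{equation}\label{factor}
F(D_{\chi e^{i\eta}})w=\sum_{j,l}\big(F(A(\eta))G(\eta)^{-1}\big)_{jl}\,\langle w,\omega_l(\eta)\rangle_{L^2(\mathcal F)}\,\omega_j(\eta).
\end{equation}
Let $\psi$ be the member of a partition of unity on $\T$ belonging to this chart. Let $\psi'$ be a cutoff supported in the chart and equal to $1$ on the support of $\psi$. Identify $L^p(M_{\rm ab})$ with $\ell^p(\Gamma;L^p(\mathcal F))$. After multiplication by $\psi$, each term of \eqref{factor} is a composition of three multipliers on $\T$:
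\[
w\mapsto\psi'\langle w,\omega_l\rangle,\qquad m=\psi\,\big(F(A)G^{-1}\big)_{jl},\qquad c\mapsto c\,\psi'\omega_j.
\]
The functions $\psi'\omega_j$ are smooth on $\T$ with values in $L^\infty(\mathcal F)$, and do not depend on $F$. So the first and third multipliers have summable Fourier coefficients. They are bounded from $L^p(M_{\rm ab})$ to $\ell^p(\Gamma)$, and from $\ell^p(\Gamma)$ to $L^p(M_{\rm ab})$, respectively.

The scalar function $m$ satisfies \eqref{symbol} on all of $V$. It is an $L^p$ multiplier by Proposition \ref{mult}. Being smooth and supported in a fixed chart, it is then an $\ell^p(\Gamma)$ multiplier with a comparable bound, by the usual periodization theorem. Summing over the charts gives
\begin{equation}\label{max}
\|F(D)\|_{L^p(M_{\rm ab})\to L^p(M_{\rm ab})}\le C_p\|F\|_{(k)}.
\end{equation}

\subsection{Arbitrary covers and removal of the cutoff}
Every abelian cover has the form $M=M_{\rm ab}/\Gamma'$. For $F$ as above, $F(D)$ acts on $\ell^p(\Gamma;L^p(\mathcal F))$ by convolution with a summable operator-valued kernel. On $M$ its symbol is the restriction of $F(D_\chi)$ to the characters of $\Gamma/\Gamma'$, so it acts by convolution with the pushforward of this kernel. The transference principle for amenable groups \cite{CW} says that pushforward does not increase the $\ell^p$ convolution norm. Thus \eqref{max} holds on $M$ with the same constant.

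For a general $F$ with $F(0)=0$, apply this to
\[
F_s(\lambda)=(1-\varphi(\lambda/s))\varphi(\lambda)F(\lambda).
\]
The norms $\|F_s\|_{(k)}$ are bounded by $C\|F\|_{(k)}$ as $s\to0$, and $F_s(D)\to(\varphi F)(D)$ strongly on $L^2$. Fatou's lemma completes the proof of Theorem \ref{main}.\qed

\section{Riesz transform}\label{s5}

\subsection{Proof of Theorem \ref{riesz}}
Theorem \ref{main} applies to $\sgn(\lambda)$, to the indicator function of $\{0\}$, and uniformly in $t$ to $e^{-t\lambda^2}$. This bounds $T_q$, $\Pi$ and the heat semigroup. For $v\in C_0^\infty$, the forms $e^{-t\Delta}v$ converge to $\Pi v$ in $L^2$ and are bounded in every $L^s$ with $1<s<\infty$. By interpolation and density,
\begin{equation}\label{strong}
e^{-t\Delta}\to\Pi\quad\text{strongly on }L^p\text{ as }t\to\infty.
\end{equation}

Let $T_\pm$ be the components of $\sgn(D)$ of degree $\pm1$, and put $P_d=T_+T_-$ and $P_\delta=T_-T_+$. On $L^2$, the operators $\Pi,P_d,P_\delta$ are the three Hodge projectors. They extend to complementary bounded projectors on $L^p$. It remains to identify their ranges. We use that for $v\in C_0^\infty$ and bounded $t$, the form $e^{-t\Delta}v$ and its derivatives have Gaussian decay, because $M$ has bounded geometry.

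The range of $\Pi$ consists of $L^p$ limits of $L^2$ harmonic forms, so its elements are closed and coclosed. Conversely, if $u\in L^p$ and $\Delta u=0$, then $\langle u,e^{-t\Delta}v\rangle$ is independent of $t$, and $u=\Pi u$ by \eqref{strong}.

Next, $P_d\,dv=dv$ for $v\in C_0^\infty$. By \eqref{strong} we also have, in $L^p$,
\[
P_dv=\lim_{t\to\infty}P_d(1-e^{-t\Delta})v=\lim_{t\to\infty}d\int_0^t\delta e^{-s\Delta}v\,ds.
\]
Hence the range of $P_d$ is $\overline{dC_0^\infty}$. In the same way the range of $P_\delta$ is $\overline{\delta C_0^\infty}$. Finally, a closed form $u\in L^p$ annihilates the range of $P_\delta$ in $L^{p'}$, so $P_\delta u=0$.\qed

\subsection{Proof of Corollary \ref{kahler}}
By Theorem \ref{riesz}, reduced $L^p$ cohomology is isomorphic to $\ker_{L^p}\Delta$. For a K\"ahler metric, $\Delta$ commutes with the projections onto bidegrees, with the Lefschetz operator and with its adjoint. These are bounded bundle maps. The pointwise bidegree decomposition and Lefschetz isomorphisms therefore restrict to $\ker_{L^p}\Delta$. On a complete K\"ahler manifold the $L^2$ harmonic $(m,0)$-forms are the $L^2$ holomorphic ones, so the Bergman projection is a restriction of $\Pi$.\qed

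\section{Sobolev estimates}\label{s6}

We prove Theorem \ref{sob}. Write $Z_t=e^{-t\Delta_q}(1-\Pi)$ and $\nu=\nu_q$.

\subsection{Heat decay}
For $t\ge1$, the trace of $e^{-t\Delta_{q,\chi}}$ on the complement of its harmonic forms lies between $e^{-t\lambda_q(\chi)}$ and $Ce^{-t\lambda_q(\chi)/2}$. The upper bound also holds pointwise for its integral kernel. The trace $\Tr_\Gamma Z_t$ and the kernel of $Z_t$ are the integrals of these quantities over $\T$.

If $\nu<\infty$, the $s$-neighbourhood of $\Sigma_q$ has measure comparable to $s^\nu$ for $s\le1$, as $\Sigma_q$ is a finite union of cosets. Corollary \ref{eig} then gives \eqref{NS} and $\|Z_t\|_{L^1\to L^\infty}\le Ct^{-\nu/2}$. Interpolating with the uniform bounds of Theorem \ref{main}, we obtain
\begin{equation}\label{decay}
\|Z_t\|_{L^p\to L^r}\le Ct^{-\frac\nu2(\frac1p-\frac1r)},\qquad t\ge1,\quad1<p\le r<\infty.
\end{equation}
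If $\nu=\infty$, the corollary gives a spectral gap. Then the trace and all the norms in \eqref{decay} decay exponentially.

\subsection{Sufficiency}
Put $\sigma=1/p-1/r$. Let $s\in\{1,2\}$ and suppose $s/\nu\le\sigma\le s/n$. We show that
\[
\Delta_q^{-s/2}(1-\Pi)=c_s\int_0^\infty t^{s/2-1}Z_t\,dt
\]
maps $L^p$ to $L^r$. The integral over $(0,1)$ does so because $\sigma\le s/n$. This uses the Gaussian bounds for small time, the local Hardy--Littlewood--Sobolev inequality, and the boundedness of $\Pi$.

The integral over $(1,\infty)$ converges in operator norm if $\nu=\infty$ or $\sigma>s/\nu$. In the remaining case $\sigma=s/\nu>0$ we follow Varopoulos \cite{Va}. Choose $r_1\in(r,\infty)$. By \eqref{decay},
\[
\Big\|\int_1^Tt^{s/2-1}Z_t\,dt\Big\|_{L^p\to L^p}\le CT^{\frac\nu2(\frac1p-\frac1r)},\qquad
\Big\|\int_T^\infty t^{s/2-1}Z_t\,dt\Big\|_{L^p\to L^{r_1}}\le CT^{-\frac\nu2(\frac1r-\frac1{r_1})}.
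\]
Optimizing in $T$ gives weak type $(p,r)$. The same holds for nearby pairs with the same $\sigma$, so Marcinkiewicz interpolation gives strong type.

Apply this bound to $\Delta_q^{s/2}v$. For $s=2$ we get the estimate for $\Delta_q$. For $s=1$ we get \eqref{sobineq}, since $\Delta^{1/2}v=\sgn(D)Dv$ and $\sgn(D)$ is bounded on $L^p$.

\subsection{Necessity}
Assume \eqref{sobineq}. The operator $\Pi=e^{-\Delta}\Pi$ maps $L^p$ to $L^r$. Testing on forms concentrated in small balls therefore gives $\sigma\le1/n$.

Next, apply \eqref{sobineq} to $e^{-t\Delta}v$, which is allowed by Gaussian decay. Theorem \ref{main} for $\sqrt t\,\lambda e^{-t\lambda^2}$ then gives $\|Z_t\|_{L^p\to L^r}\le Ct^{-1/2}$.

If $\sigma=0$, duality and interpolation show that $\|Z_t\|_{L^2\to L^2}\to0$. There is then a spectral gap, and $\nu=\infty$ by \eqref{NS}.

Let $\sigma>0$. Interpolate the last bound with the uniform bounds for $Z_t$ on the spaces $L^s$, $1<s<\infty$. For $1/p_1$ in a compact subset of $(0,1)$ and $\theta=1/p_1-1/r_1\geq 0$ small, this gives $\|Z_t\|_{L^{p_1}\to L^{r_1}}\le Ct^{-\theta/(2\sigma)}$. Composing finitely many such steps yields
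\[
\|Z_t\|_{L^2\to L^s}\le C_st^{-(\frac12-\frac1s)/(2\sigma)},\qquad2<s<\infty.
\]
Since $e^{-\Delta}$ maps $L^s$ to $L^\infty$, we get
\[
\Tr_\Gamma Z_{2t+2}\le C\|Z_{t+1}\|_{L^2\to L^\infty}^2\le C_st^{-(\frac12-\frac1s)/\sigma}.
\]
Comparing with \eqref{NS} and letting $s\to\infty$ gives $\sigma\ge1/\nu$.\qed

\section{Analytic torsion and the proof of Theorem \ref{tors}}\label{s7}

Only here do we use that the members of $\W$ are \emph{torsion} cosets.

\begin{lemma}\label{count}
There is $C$ such that for every finite subgroup $K\subset\T$ and every $s>0$,
\[
\#\{\chi\in K:\ \vartheta(\chi)\le s\}\le Cs\,|K|.
\]
\end{lemma}

\begin{proof}
We may assume $s$ small. Each member of $\W$ is defined by finitely many equations $\chi(\gamma)=\omega$, with $\gamma\in\Gamma$ and $\omega$ a root of unity. Choose $m$ with $\omega^m=1$ for all these equations. If $\vartheta(\chi)\le s$, then $0<|\chi(\gamma)-\omega|\le Cs$ for one of them. As $s$ is small, it follows that
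\[
0<|\chi(\gamma)^m-1|\le C's.
\]
The homomorphism $\chi\mapsto\chi(\gamma)^m$ maps $K$ onto the group of $L$-th roots of unity for some $L$, with fibres of equal size. At most $C''sL$ of these roots are different from $1$ and within distance $C's$ of it. Summing over the finitely many equations proves the lemma.
\end{proof}

The spectrum of a finite abelian cover of degree $N$ is the union of the spectra of the $\Delta_\chi$, for $\chi$ in a subgroup $K$ of order $N$ of the character group of $H_1(X,\Z)$. Each $\Delta_\chi$ has a bounded number of eigenvalues in $[0,1]$. By Corollary \ref{eig}, it has one in $(0,\lambda]$ only if $\vartheta(\chi)\le C\sqrt\lambda$. Lemma \ref{count} gives the first assertion of Theorem \ref{tors}.

For the second, put $\ell(\chi)=\log\det\Delta_{q,\chi}$. In a chart, $\ell$ is a continuous function plus the sum of the logarithms of the positive eigenvalues in degree $q$ on $E_\chi(\eta)$. So it is continuous outside the union of $\W$, which is a closed null set. By Corollary \ref{eig},
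\begin{equation}\label{logbound}
|\ell(\chi)|\le C\big(1+\log(1/\vartheta(\chi))\big)\qquad\text{for all }\chi\in\T.
\end{equation}

Let $K_j\subset\T$ be the group of characters trivial on $\Gamma_j$. The normalized logarithmic determinant of $M/\Gamma_j$ is the average of $\ell$ over $K_j$. The uniform measures on the $K_j$ converge weakly to Haar measure, since each nontrivial Fourier coefficient eventually vanishes. By \eqref{logbound} and Lemma \ref{count}, $\ell$ is uniformly integrable with respect to these measures. The averages therefore converge to $\int_\T\ell\,d\chi$.

By the Bloch decomposition, this integral is the logarithm of the $L^2$ determinant of $\Delta_q$ on $M$. The weighted alternating sum over $q$ gives the statement on torsion.\qed

\end{document}
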